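# The gap of the 2D Ising model in a Transverse Field; rigorous bounds on its critical behaviour and a polynomial-time calculation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive error bounds for the finite-size study of the Ising model in a Transverse Field on the square lattice. The key step is that the lowest excitation carries at least half of the spectral weight of the magnetization. It follows that the critical exponent of the gap lies between 1/2 and 1, and that the scaled gap of a torus of width $W$ locates the critical field within $O(\log^2W/W)$. The critical field and the gap of the infinite lattice can be computed to precision $\epsilon$ in randomized time polynomial in $1/\epsilon$. In contrast, a Density Matrix Renormalization calculation provably needs a number of states exponential in $W$.

## I. Introduction

Quantum phase transitions are usually located by extrapolating from small systems. Du Croo de Jongh and van Leeuwen [1] did this for the Ising model in a Transverse Field (ITF), using the Density Matrix Renormalization Group (DMRG) on lattices of width $W\le6$. Crossings of the scaled gaps $W\Delta$ gave them a critical field $H_c=3.046$ and a gap exponent $0.66$. Like Liang and Pang [2], they observed that the required number of states grows exponentially with $W$.

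Monte Carlo work has since given $H_c=3.04438(2)$ and $3.044330(6)$ [3], and the conformal bootstrap gives $\nu\approx0.630$ [4]. These values rest on a scaling hypothesis. Some property of the model has to justify it, because for general lattice Hamiltonians the existence of a gap is undecidable [5].

Much less has been proved. The transition is sharp [6] and continuous [7]. Björnberg [8] determined the susceptibility exponent in three or more space dimensions. In two dimensions the Aizenman–Graham argument [9] on which he builds leads only to a gap exponent of at most 2. The *classical* cubic lattice has recently seen bounds on the critical point [10] and scaling relations [11]. They do not transfer to the ITF, which has no symmetry between space and time. Finally, the ground state energy of a finite ITF can be approximated in polynomial time [12], but this does not say how large a lattice is needed.

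The new ingredient here is a lower bound on the weight of the lowest excitation. It turns an inequality for correlations into an inequality for the slope of the gap, and this lowers the bound on the exponent from 2 to 1. We add a bound on the finite-size error that is uniform through the transition. We do not assume scaling or a value of the dynamical exponent $z$. No numerical work is reported.

Section II introduces the model and the known inequalities. Section III contains the derivations: the limitation of the DMRG, the finite-size error, the slope of the gap and an algorithm. Section IV gives the consequences for the gap, the exponent and the transition point.

## II. The ITF

### A. The Model

Let $\Lambda$ be an $L\times W$ lattice with $N=LW$ sites and $W\le L\le5W$. Each direction is open or periodic. With Pauli matrices $S^\alpha_i$ and $\sigma_i=S^x_i$, the Hamiltonian is

$$\mathcal H=-J\sum_{\langle ij\rangle}\sigma_i\sigma_j+H\sum_iS^z_i .\tag{1}$$

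We put $J=1$ after differentiating, and take $0<H\le5$. The letters $c,C$ denote positive absolute constants unless stated otherwise.

Spin reversal splits the states into an even and an odd class. In the $S^z$ basis the Perron–Frobenius theorem applies to each class. The lowest even state $|0\rangle$ (the ground state) and the lowest odd state $|1\rangle$ are therefore simple, and $\langle1|\sigma_i|0\rangle>0$. As in [1], the gap is $\Delta_\Lambda=E_1-E_0$. It is the exact decay rate in $\tau$ of

$$G_\Lambda(i,j;\tau)=\langle0|\sigma_i\,e^{-|\tau|(\mathcal H-E_0)}\sigma_j|0\rangle .$$

On a torus we write $u(\tau)=\sum_jG_\Lambda(0,j;\tau)$ and $\chi=\int u\,d\tau$. The quantities $u_k(\tau)$ and $\chi_k$ are defined in the same way with a factor $e^{ik\cdot j}$. For large $\tau$ we have $u(\tau)\simeq we^{-\Delta\tau}$, which defines the *weight* $w$. The double commutator of $\sum_i\sigma_i$ with $\mathcal H$ gives $-u'(0^+)=2H|\langle S^z\rangle|\le2H$. Hence

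$$w\le 2H/\Delta,\qquad \chi\le4H/\Delta^2 .\tag{2}$$

### B. Critical Behaviour

With a time step $a$ the model maps onto a classical ferromagnet. The couplings are $aJ$ within a time slice and $K'$ between slices, where $e^{-2K'}=\tanh aH$. Its correlations tend to $G_\Lambda$ as $a\to0$ and the time extent grows, for free or periodic ends. For finite $\Lambda$ the convergence holds in a complex neighbourhood of $(J,H)$, so derivatives converge too.

For a classical ferromagnet with couplings $K_{yz}$, write $g_{pq}=\langle\sigma_p\sigma_q\rangle$. Let $U(p,q,y,z)$ be the fourth cumulant, and let a semicolon denote a covariance. We use the following published results.

* **Griffiths** [13]. Correlations are nonnegative and increase with every coupling. So $\Delta_\Lambda$ increases with $H$ and decreases when sites or bonds are added. In particular $\Delta_\Lambda\le2H$.

* **Simon–Lieb** [14]. Let $g^S$ be the correlation of the system restricted to a set $S\ni p$, with $g^S_{pq}=0$ for $q\notin S$. Then
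$$g_{pq}\le g^S_{pq}+\sum_{y\in S,\,z\notin S}g^S_{py}K_{yz}\,g_{zq}.\tag{3}$$
The case $q\in S$ follows from the usual case $q\notin S$ by coupling an extra spin weakly to $q$.

* **Lebowitz** [15] **and Aizenman–Graham** [9]. With a sum over ordered pairs,
$$0\le-U(p,q,y,z)\le\sum_{(r,s)}\tanh K_{rs}\,\langle\sigma_p\sigma_q;\sigma_r\sigma_s\rangle\,g_{ys}g_{zs}+g_{pq}(g_{py}g_{pz}+g_{qy}g_{qz}).\tag{4}$$

* **Ding–Song–Sun** [16, Corollary 1.3]. In a longitudinal field of arbitrary signs, $\langle\sigma_y;\sigma_z\rangle$ is at most its zero-field value. Expanding to second order in the field gives, for every real linear combination $Y$ of spins,
$$\langle Y^2;\sigma_y\sigma_z\rangle\le2\langle Y\sigma_y\rangle\langle Y\sigma_z\rangle .\tag{5}$$

Two further results concern the quantum model directly.

* **Infrared bound** [17,8]. On a torus with even sides, $\chi_k\le1/e(k)$ for $k\ne0$, where $e(k)=4-2\cos k_1-2\cos k_2$.

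* **Lieb–Robinson** [18]. For an absolute constant $v$, $\|[\sigma_i(t),\sigma_j]\|\le Ce^{v|t|-|i-j|}$.

Let $\Delta_R$ be the gap of the open square of side $2R+1$. It decreases with $R$ to a limit $\Delta_\infty(H)$. We define $H_c=\sup\{H:\Delta_\infty(H)=0\}$. The gap exponent $z\nu$, if it exists, is defined by $\Delta_\infty=(H-H_c)^{z\nu+o(1)}$. It is the exponent estimated in [1], where $z=1$ was assumed.

## III. The Method

### A. Limitations of a Truncated Basis

A *band* is a column of $W$ sites. In a DMRG state with $m$ states per block, the reduced density matrix of the first $l$ bands has rank at most $m$ for every $l$.

**Proposition 1.** *For each $H$ there are $c_H,\eta_H>0$ such that, for large $W$, every such state with $m\le e^{c_HW}$ has energy at least $E_0+\eta_HN$.*

*Proof.* Consider a bond $(i,j)$ across a cut between two bands. Its *patch* consists of $i$, $j$ and their six other neighbours. Let $h=h_A+h_B-\sigma_i\sigma_j$ collect the terms of (1) that touch $i$ or $j$, with $h_A$ to the left of the cut and $h_B$ to the right.

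We first show that if the state of the patch is a product across the cut, some quantum channel on $\{i,j\}$ lowers $\langle h\rangle$. Suppose that none does. Infinitesimal unitary and dissipative channels then give

$$\langle[h,O]\rangle=0,\qquad\langle O^\dagger[h,O]\rangle\ge0$$

for all operators $O$ on $\{i,j\}$. The nonnegative form $\langle O'^\dagger[h,O]\rangle$ has the value $-2H\langle S_i^z\rangle$ at $O=O'=\sigma_i$, and the value $2\mathrm iH$ at $O=\sigma_i$, $O'=S^y_i$. By Cauchy–Schwarz, $\langle S^z_i\rangle\ne0$. Likewise $\langle S^z_j\rangle\ne0$, so $|\langle\sigma_j\rangle|<1$.

The first condition, for $O=S_i^y$ and $O=\sigma_j$, reads $\langle[h_A,S_i^y]\rangle=2\mathrm i\langle S^z_i\rangle\langle\sigma_j\rangle$ and $\langle[h_B,\sigma_j]\rangle=0$. Therefore

$$\langle[h,S^y_i\sigma_j]\rangle=2\mathrm i\langle S^z_i\rangle(\langle\sigma_j\rangle^2-1)\ne0,$$

which is a contradiction. By compactness, the energy of every product state of the patch can be lowered by at least some $\gamma>0$.

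Next place $n=\lfloor W/4\rfloor$ disjoint patches along the cut. We use the conditioning argument of Brandão and Harrow [19]. Measure the left halves of $k$ randomly chosen patches, one after another, with a fixed informationally complete measurement. The outcomes carry at most $\log m$ of information about the right side.

By the chain rule, there is a set of fewer than $k$ patches with the following property. Given their outcomes, the outcome of another patch has mutual information at most $(\log m)/k$ with the right side, on average over that patch. By Pinsker's inequality and informational completeness, the other patches are then on average within $C\sqrt{(\log m)/k}$ of product states.

Measure this set, and apply the best channel to every other patch. The mean energy falls by at least

$$(n-k)\Big(\gamma-C\sqrt{(\log m)/k}\Big)-Ck .$$

This exceeds $\gamma n/2$ if $k/n$ is a small constant and $c_H$ is small enough.

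Repeat the procedure at every fourth cut, from left to right, omitting the end bands. Earlier operations act on one side of each later cut, so no outcome raises the rank there. The total decrease is proportional to $N$, and the energy cannot fall below $E_0$. ∎

This proves the exponential growth observed in [1,2] as a lower bound. It holds at every field and for any way of optimizing the states.

### B. The Connection with the Infinite Lattice

**Proposition 2.** *Let $\alpha_R=C_1\log R/R$, with a suitable absolute constant $C_1$. For large $R$ and $W\ge2R+2$,*

$$\Delta_R^2-\alpha_R^2\le\Delta_\Lambda^2\le\Delta_R^2 .\tag{6}$$

*Proof.* The upper bound is Griffiths' inequality. For the lower bound, let $G_R$ be the correlation of the square centred at $0$, and define

$$F(\kappa)=\max_i\sum_j\int e^{\kappa\tau}G_\Lambda(i,j;\tau)\,d\tau,\qquad \varphi(\kappa)=\sum_y\int e^{\kappa\tau}G_R(0,y;\tau)\,d\tau .$$

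In $\varphi$ there is one term for each of the $4(2R+1)$ bonds leaving the square, with $y$ its inner end. Both functions increase with $\kappa\ge0$.

Apply (3) with $S$ the part of $\Lambda$ inside the square centred at $i$, taken at all times. For $\kappa<\Delta_\Lambda$ this gives

$$F(\kappa)\le\sum_j\int e^{\kappa\tau}G_R(0,j;\tau)\,d\tau+\varphi(\kappa)F(\kappa).\tag{7}$$

The function $F$ diverges as $\kappa\uparrow\Delta_\Lambda$. So if $\varphi(\kappa)<1$ for some $\kappa<\Delta_R$, then $\Delta_\Lambda\ge\kappa$.

We may assume $\Delta_R>\alpha_R$. Drop the index $R$ and take $\kappa^2=\Delta^2-\alpha^2$. Each term of $\varphi$ equals

$$\int\frac{2E}{E^2-\kappa^2}\,d\mu(E),$$

where the spectral measure $\mu$ is real, is supported on $E\ge\Delta$, and has total variation at most 1. The Lieb–Robinson bound gives $|\int\sin(Et)\,d\mu|\le Ce^{v|t|-R}$.

We split the integrand as in the proof of exponential clustering [20], but with a Chebyshev-type filter. Put

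$$Q(E)=\frac{\cos\big(T\sqrt{E^2-\Delta^2}\big)}{\cosh T\alpha},\qquad f(E)=\frac{2E\,(1-Q(E))}{E^2-\kappa^2}.$$

Since $Q(\pm\kappa)=1$, the function $f$ is entire, odd and of exponential type $T$. We also have $|\mathrm{Im}\sqrt{E^2-\Delta^2}|\le|\mathrm{Im}\,E|+\Delta$. The $L^2$ norm of $f$ on the line $\mathrm{Im}\,E=1$ is therefore at most $Ce^{T(1+\Delta)}$. By the Paley–Wiener theorem,

$$f(E)=\int_0^T\tilde f(t)\sin Et\,dt,\qquad\int_0^T|\tilde f|\,dt\le C\sqrt T\,e^{T(2+\Delta)}\le Ce^{13T},$$

where we used $\Delta\le10$. Choosing $T=R/(2v+26)$ gives $|\int f\,d\mu|\le Ce^{-R/2}$.

On the support of $\mu$, the remaining part of the integrand is at most $2\Delta/(\alpha^2\cosh T\alpha)$ in absolute value. For $C_1=8(v+13)$ we have $T\alpha=4\log R$, so this part is $O(R^{-2})$. Thus $\varphi(\kappa)=O(1/R)<1$. ∎

A single-site set $S$ in (7) gives $\Delta_\infty>0$ for $H>4$. The exact solution of the chain [21] gives $\Delta_\infty=0$ for $H\le1$. Hence $1\le H_c\le4$.

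If $\Delta_\infty>0$, then (7) at $\kappa=0$ bounds the susceptibility uniformly in $\Lambda$. Conversely, correlations decay exponentially above the magnetic transition [6]. So $H_c$ is also the magnetic transition point.

### C. Exploiting the Symmetries

In this subsection $\Lambda$ is a torus. The danger is a slow excitation of very small weight, which would set the gap while hardly affecting the susceptibility. Translation and time-reflection symmetry exclude it.

**Proposition 3.** *For all $\tau\ge0$, $u(2\tau)\le2u(\tau)^2/u(0)$. Consequently $w\ge u(0)/2$.*

*Proof.* We vary couplings at fixed spin means, an idea taken from Li, Mei and Xia [11]. Consider the classical system with free ends, placed symmetrically about the slices 0 and 1. Multiply the couplings between these two slices by $\lambda\in[0,1]$. Let $M_t$ be the total spin of slice $t$, and put $X=M_{-n}+M_{n+1}$ and $P=M_0+M_1$. Define

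$$q(\lambda)=\min_b\,\langle(X-bP)^2\rangle_\lambda=\langle X^2\rangle_\lambda-\frac{\langle XP\rangle_\lambda^2}{\langle P^2\rangle_\lambda}.$$

The minimizer $Y=X-bP$ satisfies $\langle YP\rangle_\lambda=0$. By symmetry, $Y$ is then uncorrelated with *each* spin in the slices 0 and 1. Inequality (5) gives

$$q'(\lambda)=K'\sum_i\langle Y^2;\sigma_{i,0}\sigma_{i,1}\rangle_\lambda\le0 .$$

At $\lambda=0$ the two halves are independent. Hence

$$q(1)\le q(0)\le2\langle M_{-n}^2\rangle_0\le2\langle M_{-n}^2\rangle_1 ,$$

where the last step is Griffiths' inequality. Writing out $q(1)$, we find

$$2\langle M_{-n}M_{n+1}\rangle_1\le\langle XP\rangle_1^2/\langle P^2\rangle_1 .$$

In the quantum limit, with $na\to\tau$, the left side tends to $2Nu(2\tau)$ and the right side to $4Nu(\tau)^2/u(0)$. This is the first claim. Letting $\tau\to\infty$ gives $w\le2w^2/u(0)$. ∎

**Proposition 4.** *On a torus with even sides,*

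$$\frac{\partial\Delta}{\partial H}\ge\frac{c}{\log(2+1/\Delta)+(W\Delta)^{-2}},\qquad\frac{\partial\Delta^2}{\partial H}\le56 .\tag{8}$$

*Proof.* In the classical system with periodic time,

$$\partial_Jg_{pq}=a\sum_{\langle yz\rangle}\big[g_{py}g_{zq}+g_{pz}g_{yq}+U(p,q,y,z)\big],$$

where the sum is over spatial bonds. Insert (4), and sum $q$ over the slice at time $\tau$ from $p$. Three facts simplify the result.

* We have $a\sum_{\langle yz\rangle}g_{ys}g_{zs}\le2a\sum_yg_{ys}^2$. This tends to $2B$, where $B=\sum_j\int G_\Lambda(0,j;\tau)^2d\tau$ is the bubble diagram.
* The sum of $\tanh K_{rs}\langle\sigma_p\sigma_q;\sigma_r\sigma_s\rangle$ over ordered pairs is at most $2(J\partial_J+\partial_{K'})g_{pq}$.
* We have $\partial_{K'}=-a^{-1}\sinh(2aH)\,\partial_H$, which tends to $-2H\partial_H$.

In the quantum limit we obtain

$$\partial_Ju\le4\,u*u\le\partial_Ju+4B\,(\partial_Ju-2H\partial_Hu+u),$$

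where $*$ is convolution in time.

Divide by $\tau u(\tau)$ and let $\tau\to\infty$. The level $|1\rangle$ is simple, so $(u*u)/(\tau u)\to w$, and $\partial u/(\tau u)\to-\partial\Delta$ for both derivatives. Thus

$$-\partial_J\Delta\le4w\le-\partial_J\Delta+4B\,(-\partial_J\Delta+2H\partial_H\Delta).$$

The gap is homogeneous of degree one in $(J,H)$, so $-\partial_J\Delta=H\partial_H\Delta-\Delta$. It follows that

$$\frac{4w}{1+12B}\le H\partial_H\Delta\le\Delta+4w .\tag{9}$$

The right inequality, with (2) and $\Delta\le2H$, gives $\partial_H\Delta^2\le8H+16\le56$.

For the left inequality, note that $0\le u_k(\tau)\le u_k(0)\le u(0)$. Parseval's identity then gives

$$B=\frac1N\sum_k\int u_k^2\,d\tau\le u(0)\,\chi_{\rm loc},\qquad\chi_{\rm loc}=\frac1N\sum_k\chi_k .$$

By Proposition 3 the large factor $u(0)\ge1$ cancels between $w$ and $B$:

$$\frac{\partial\Delta}{\partial H}\ge\frac{2}{H(1+12\chi_{\rm loc})}.\tag{10}$$

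It remains to bound $\chi_{\rm loc}$. For $k\ne0$ we have $\chi_k\le\min(\chi,1/e(k))$. At most $CNs$ nonzero momenta have $e(k)\le s$. Therefore

$$\chi_{\rm loc}\le\frac\chi N+\int_0^\chi\min(1,C/x)\,dx\le\frac{C}{(W\Delta)^2}+C\log(2+1/\Delta),$$

where we used (2). Inserting this in (10) completes the proof. ∎

### D. The Implementation

**Proposition 5.** *For rational $1\le H\le5$, a randomized algorithm computes $\Delta_\Lambda$ within $\epsilon$ in time polynomial in $N$, $1/\epsilon$ and the length of $H$.*

*Proof.* Reverse the sign of $H$, which is a unitary change. Let $V=\sum_{\langle ij\rangle}\sigma_i\sigma_j$, take $a\le1/(7N)$, and put

$$\mathcal T=e^{aV/2}\,e^{aH\sum_iS_i^z}\,e^{aV/2}.$$

Then $\|\mathcal T-e^{-a\mathcal H}\|\le Ca^2N^2$. By Weyl's inequality, the largest even and odd eigenvalues of $\mathcal T$ satisfy

$$a^{-1}\log(\lambda_0/\lambda_1)=\Delta_\Lambda+O(aN^2).$$

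Two $S^z$ configurations of the same class differ by flipping the ends of fewer than $N$ bonds. So every entry of $\mathcal T$ within a class is at least $(a/2)^N/e$, while $\|\mathcal T\|\le e$. Every component of the two leading normalized eigenvectors is therefore at least $(a/2)^N/e^2$.

Let $\Omega$ be the state with all $S^z_i=1$, and define

$$\Gamma=\frac{\langle\Omega|\sigma_i\mathcal T^n\sigma_i|\Omega\rangle}{\langle\Omega|\mathcal T^n|\Omega\rangle}.$$

Since $\mathcal T$ is positive definite, the bound on the components gives

$$|\log\Gamma+n\log(\lambda_0/\lambda_1)|\le2N\log(2/a)+4 .$$

Choose $a=c\epsilon/N^2$ and $na=CN\epsilon^{-1}\log(N/\epsilon)$. Then $-\log\Gamma/(na)$ is within $\epsilon/2$ of $\Delta_\Lambda$, and it suffices to know $\Gamma$ up to a constant factor.

The number $\Gamma$ is a two-point function of a classical zero-field ferromagnet with $N(n+1)$ spins. Round each $\tanh K$ to a rational number, with relative error at most the inverse number of bonds. This changes $\Gamma$ by a bounded factor, since its high-temperature expansion is a ratio of two sums of positive terms.

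Goldberg and Jerrum [22, Theorem 2], building on Jerrum and Sinclair [23], approximate such a correlation to any relative error in polynomial time, with success probability 3/4. Taking the median of repeated runs makes the failure probability exponentially small. ∎

## IV. Results

### A. The Accuracy of the Gap

**Theorem 1.** *For open, cylindrical and periodic lattices, and uniformly in $0<H\le5$,*

$$|\Delta_\Lambda^2-\Delta_\infty^2|\le\epsilon_W^2,\qquad\epsilon_W=C\log W/W .\tag{11}$$

*Proof.* Take $R=\lfloor W/2\rfloor-1$. By (6), both $\Delta_\Lambda^2$ and $\Delta^2_\infty$ lie in $[\Delta_R^2-\alpha_R^2,\Delta_R^2]$. Small $W\ge2$ are covered by enlarging $C$. ∎

As a uniform limit of continuous functions, $\Delta_\infty$ is continuous, so $\Delta_\infty(H_c)=0$. Hence

$$W\Delta_\Lambda(H_c)\le C\log W .\tag{12}$$

Up to the logarithm, this is the upper half of the scaling hypothesis of [1]. Equation (11) is also a finite-size criterion of the kind Knabe [24] found for frustration-free models: a finite gap larger than $\epsilon_W$ proves that the infinite lattice is gapped.

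### B. The Phase Transition and the Critical Exponent

**Theorem 2.** *For $H=H_c+\delta$ with $\delta>0$ and $H\le5$,*

$$\frac{c\,\delta}{\log(2+1/\delta)}\le\Delta_\infty\le\sqrt{56\,\delta}.\tag{13}$$

*In particular, if the gap exponent exists, then $1/2\le z\nu\le1$.*

*Proof.* Integrate the second inequality of (8) from $H_c$ to $H$ and let $W\to\infty$. This gives the upper bound.

For the lower bound, integrate the first inequality of (8) from some $H_1>H_c$ to $H$. By Theorem 1, the term $(W\Delta)^{-2}$ tends to zero uniformly on this interval. Letting $W\to\infty$ and then $H_1\downarrow H_c$, we find

$$\int_0^{\Delta_\infty}\log(2+1/s)\,ds\ge c\delta .$$

Thus $\Delta_\infty\log(2+1/\Delta_\infty)\ge c\delta$. This first gives $\Delta_\infty\ge c\delta^2$. Substituting that bound in the logarithm gives (13). ∎

**Theorem 3.** *On a torus with even sides, every field with $1/2\le W\Delta_\Lambda\le2$ satisfies*

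$$|H-H_c|\le C\log^2W/W .\tag{14}$$

*Proof.* Write $y=W\Delta_\Lambda$. If $H>H_c$ and $y\le2$, then Theorem 1 gives $\Delta_\infty\le C\log W/W$, and Theorem 2 gives (14).

For $H<H_c$, use $\log(2+W/y)\le C(\log W+y^{-2})$. The first inequality of (8) becomes

$$\frac{d}{dH}\Big(y\log W-\frac1y\Big)\ge cW .$$

Integrating up to $H_c$ and using (12) yields

$$1/y\ge cW(H_c-H)-C\log^2W .\tag{15}$$

For $y\ge1/2$ this is (14). ∎

The estimator of [1] is slightly different. It is the field where the scaled gaps of *consecutive* widths cross, following Nightingale [25]. Fix an integer aspect ratio $L/W\le5$, and write $y_W$ for the scaled gap at width $W$. Theorem 1 gives $|\Delta_\Lambda-\Delta_\infty|\le\epsilon_W^2/\Delta_\infty$, so

$$y_{W+1}-y_W\ge\Delta_\infty-(2W+1)\epsilon_W^2/\Delta_\infty .$$

By Theorem 2 the right side is positive for $H-H_c\ge C\log^2W/\sqrt W$. No crossing can lie in that region.

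On tori, at any fixed $H<H_c$, equation (15) gives $y_W\to0$ along even $W$. So $y_{W+1}<y_W$ for infinitely many $W$, and each of these widths, if large enough, has a crossing above $H$. The largest crossing in $(0,5]$ therefore has upper limit exactly $H_c$. We have not proved that it converges along all widths.

**Theorem 4.** *There are randomized algorithms that compute $H_c$, and $\Delta_\infty(H)$ for rational $0<H\le5$, within $\epsilon$ and with failure probability at most $p$. Their running time is polynomial in $1/\epsilon$, $\log(1/p)$ and the length of the input.*

*Proof.* For $H\le1$ the gap is zero. Otherwise choose $W=O(\epsilon^{-1}\log(1/\epsilon))$ such that $\epsilon_W\le\epsilon/2$, and apply Proposition 5 with precision $\epsilon/2$. By Theorem 1 this gives $\Delta_\infty$ within $\epsilon$.

To find $H_c$, let $\gamma>0$ be the lower bound in (13) at $\delta=\epsilon/2$. Bisect the interval $[1,4]$ as follows.

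* At the midpoint $H$, estimate $\Delta_\infty(H)$ within $\gamma/3$.
* If the estimate exceeds $\gamma/2$, then $\Delta_\infty>0$ and so $H>H_c$. Keep the lower half.
* Otherwise $\Delta_\infty<\gamma$ and so $H<H_c+\epsilon/2$. Keep the upper half.

Every interval $[H_-,H_+]$ obtained in this way satisfies $H_--\epsilon/2\le H_c\le H_+$. After $O(\log(1/\epsilon))$ steps its length is below $\epsilon/2$. A union bound over the steps controls the failure probability. The lattices used have width $O(\epsilon^{-1}\log^2(1/\epsilon))$. ∎

## V. Conclusion

The finite-size analysis of the square-lattice ITF can be carried out with proved error bounds. The gap exponent lies between 1/2 and 1, and a torus of width $W$ determines the critical field within $O(\log^2W/W)$. The critical field and the gap of the infinite lattice are computable in randomized polynomial time. The exponential cost met in [1] is thus unavoidable for the DMRG at a fixed small relative energy error, but is not inherent in the quantities being computed.

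These results add no digits to the numerical value of $H_c$. The constants have not been optimized, and the polynomial has a high degree. The existence of the exponent, the equality $z=1$, and a lower bound of order $1/W$ on the critical gap remain open.

## References

1. M. S. L. du Croo de Jongh and J. M. J. van Leeuwen, Phys. Rev. B **57**, 8494 (1998).
2. S. Liang and H. Pang, Phys. Rev. B **49**, 9214 (1994).
3. H. W. J. Blöte and Y. Deng, Phys. Rev. E **66**, 066110 (2002); C.-J. Huang *et al.*, Phys. Rev. B **102**, 094101 (2020).
4. F. Kos, D. Poland, D. Simmons-Duffin and A. Vichi, JHEP **08** (2016) 036.
5. T. Cubitt, D. Pérez-García and M. Wolf, Nature **528**, 207 (2015); X. Xu *et al.*, arXiv:2606.03836.
6. J. E. Björnberg and G. R. Grimmett, J. Stat. Phys. **136**, 231 (2009).
7. J. E. Björnberg, arXiv:1405.6946.
8. J. E. Björnberg, Commun. Math. Phys. **323**, 329 (2013).
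9. M. Aizenman and R. Graham, Nucl. Phys. B **225**, 261 (1983).
10. Z. Qiu, arXiv:2611.31872.
11. X. Li, W. Mei and A. Xia, arXiv:2612.27027.
12. S. Bravyi, Quantum Inf. Comput. **15**, 1122 (2015).
13. R. B. Griffiths, J. Math. Phys. **8**, 478 (1967).
14. B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, *ibid.* **77**, 127 (1980); H. Duminil-Copin and V. Tassion, *ibid.* **343**, 725 (2016), Lemma 2.7.
15. J. L. Lebowitz, Commun. Math. Phys. **35**, 87 (1974).
16. J. Ding, J. Song and R. Sun, Probab. Theory Relat. Fields **186**, 477 (2023).
17. F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978).
18. E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972).
19. F. G. S. L. Brandão and A. W. Harrow, Commun. Math. Phys. **342**, 47 (2016).
20. M. B. Hastings and T. Koma, Commun. Math. Phys. **265**, 781 (2006).
21. P. Pfeuty, Ann. Phys. **57**, 79 (1970).
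22. L. A. Goldberg and M. Jerrum, arXiv:1810.05830.
23. M. Jerrum and A. Sinclair, SIAM J. Comput. **22**, 1087 (1993).
24. S. Knabe, J. Stat. Phys. **52**, 627 (1988).
25. M. P. Nightingale, Physica A **83**, 561 (1976).
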